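\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,microtype}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\QS}{QS}
\DeclareMathOperator{\BiLip}{BiLip}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\inr}{inr}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\bn}{\mathbf n}
\newcommand{\bbm}{\mathbf m}
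\newcommand{\eps}{\varepsilon}

\title{Quasisymmetry of carpets of positive area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a quasisymmetric form of Whyburn's theorem for a class of
planar Sierpi\'nski carpets of positive area, which we call sparse.
Their only quasisymmetric invariant is the order of growth of a gauge
comparing the size of the holes with their spacing. Between equivalent
sparse carpets, the quasisymmetries are dense in the set of all
homeomorphisms, and they can be prescribed on finitely many peripheral
circles. The theorem applies to square carpets obtained by deleting the
central cell of an $n_k\times n_k$ grid at stage $k$. All such carpets
with nondecreasing $n_k\asymp k^\alpha$, $\alpha>1/2$, among them the
Wallis sieve, form a single quasisymmetric class, although each is
bi-Lipschitz rigid. The summability condition is sharp, and it differs
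from positivity of area. If $n_k$ is nondecreasing and
$\sum n_k^{-q}$ converges for $q=2$ but for no $q<2$, then every
quasisymmetric self-map is an isometry. Rigidity also returns when
$n_k$ grows very rapidly.
\end{abstract}

\noindent\emph{Keywords:} Sierpi\'nski carpet, quasisymmetric
classification, Whyburn's theorem, quasiconformal surgery, Loewner space.\\
\emph{2020 MSC:} 30L10, 30C62, 28A80.

\section{Introduction}

Any two planar Sierpi\'nski carpets are homeomorphic, and the
homeomorphism can be prescribed on a peripheral circle~\cite{Why58}.
The known theorems on quasisymmetric maps of carpets point in the
opposite direction. For example, a quasisymmetry between two of the
self-similar grid carpets studied by Wang and Wen~\cite{WW26} must be
one of the eight symmetries of the square. These theorems concern
carpets of area zero. How much rigidity remains when the area is
positive?

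We show that very little may remain, even for a carpet built on a
square grid with uniformly relatively separated square holes. Delete
the middle ninth of the unit square, then the middle twenty-fifth of
each remaining cell, then the middle forty-ninth, and so on. The limit
is the Wallis sieve, of area $\pi/4$. Every homeomorphism of this
carpet turns out to be a uniform limit of quasisymmetries. The reason
is a general classification in which the shapes and positions of the
holes play no part. We also determine the summability threshold at
which this flexibility gives way to rigidity.

\subsection{The class of carpets and the main theorems}

A \emph{hole} of a carpet $X\subset\CC$ is a component of
$\CC\setminus X$; the unbounded component is included. The boundaries
of the holes are the peripheral circles. A homeomorphism $f:X\to Y$
belongs to $\QS(X,Y)$ if, for some homeomorphism $\eta$ of
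$[0,\infty)$,
\[
 |x-y|\le t|x-z|\quad\Longrightarrow\quad
 |f(x)-f(y)|\le\eta(t)|f(x)-f(z)|.
\]
We write $A\asymp B$ when $A/B$ lies between two positive constants.

A \emph{gauge} is a continuous nondecreasing function
$G:\mathbb R\to[1,\infty)$ such that, for some $C\ge1$,
$\beta\in(0,1)$ and $q\in(0,2)$,
\begin{equation}\label{main:gauge}
 G(\lambda t)\le C\lambda^\beta G(t)\quad(\lambda,t\ge1),
 \qquad\int_1^\infty e^{-qG(t)}\,dt<\infty.
\end{equation}
Typical gauges behave at infinity like $\alpha\log t$ with
$\alpha>1/2$, or like $t^\beta$. Put
\[
 a(r)=\exp\bigl(-G(\log(1/r))\bigr).
\]

\begin{definition}
A planar carpet $X$ is \emph{$G$-sparse} if its peripheral circles are
uniform quasicircles and there is $C\ge1$ such that the following hold
for all sufficiently small $r>0$.
\begin{enumerate}
\item[(S)] Any two distinct holes of diameter at least $ra(r)$ are at
distance at least $r/C$.
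\item[(D)] Every disk $B(x,r)$ with $x\in X$ contains a hole of
diameter at least $ra(r)^C$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{main:classification}
Let $X$ be $G$-sparse and let $Y$ be $G'$-sparse. Then
\[
 \QS(X,Y)\ne\varnothing\quad\Longleftrightarrow\quad G\asymp G'.
\]
If $G\asymp G'$, the following also hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every homeomorphism of $X$ onto $Y$ is a uniform limit of maps
in $\QS(X,Y)$.
\item If a quasiconformal homeomorphism $F_0$ of the sphere maps holes
$H_1,\dots,H_p$ of $X$ onto holes of $Y$, then some $f\in\QS(X,Y)$
agrees with $F_0$ on $\partial H_1\cup\dots\cup\partial H_p$.
\end{enumerate}
\end{theorem}

Now let $\bn=(n_k)_{k\ge1}$ be a sequence of odd integers $n_k\ge3$,
and put $s_k=(n_1\cdots n_k)^{-1}$. The square $Q=[0,1]^2$ is the cell
of level $0$. Divide each cell of level $k-1$ into $n_k^2$ equal
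squares. The open central square is a hole of generation $k$, and the
other closed squares are the cells of level $k$. The residual set is
the carpet $S_\bn$ of Mackay, Tyson and Wildrick~\cite{MTW13}. Its area
is $\prod(1-n_k^{-2})$. Let $D_4$ be the symmetry group of $Q$.

\begin{theorem}\label{main:central}
Let $\bn$ be nondecreasing, and suppose that $S_\bn$ has positive area.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Suppose that
\begin{equation}\label{main:F}
 \sum_k n_k^{-q}<\infty\ \text{ for some }q<2,
 \qquad\text{and}\qquad\sup_k\frac{\log n_{2k}}{\log n_k}<\infty.
\end{equation}
Then $S_\bn$ is sparse, so $\QS(S_\bn)$ is dense in $\Homeo(S_\bn)$.
If $\bbm$ is also nondecreasing and satisfies~\eqref{main:F}, then
$S_\bn$ and $S_\bbm$ are quasisymmetrically equivalent if and only if
$\log n_k\asymp\log m_k$.
\item Suppose that
\begin{equation}\label{main:R}
 \sum_k n_k^{-q}=\infty\ \text{ for all }q<2,
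 \qquad\text{or}\qquad\sup_k\frac{\log n_{k+1}}{\log n_k}=\infty.
\end{equation}
If $\bbm$ is any sequence and $f\in\QS(S_\bn,S_\bbm)$, then
$\bbm=\bn$ and $f$ is the restriction of an element of $D_4$.
\item For bi-Lipschitz $f$, the conclusion of \textup{(ii)} holds
without assumption~\eqref{main:R}.
\end{enumerate}
\end{theorem}

Thus, for nondecreasing sequences with $n_{2k}\le n_k^C$, the carpets
of positive area are classified completely. The group $\QS(S_\bn)$ is
either dense in the homeomorphism group or of order eight, according
as the exponent of convergence of $(1/n_k)$ is less than $2$ or equal
to $2$.

\subsection{Related work}

Bonk~\cite{Bon11} showed that a carpet whose peripheral circles are
uniformly relatively separated uniform quasicircles is
quasisymmetric to a round carpet. Bonk, Kleiner and
Merenkov~\cite{BKM09} showed that quasisymmetries between round carpets
of area zero are M\"obius. So, if $S_\bn$ has area zero, an
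orientation-preserving quasisymmetric self-map is determined by the
images of three peripheral circles. Bonk and Merenkov~\cite{BM13,BM20}
proved that $\QS(S_\bn)=D_4$ for constant sequences. Wang and
Wen~\cite{WW26} treated general repeated patterns with a full frame,
and singled out varying central holes and positive area as cases
beyond their method. Rigidity for carpet Julia sets is proved
in~\cite{BLM16}. For convex cocompact limit sets, Ha\"issinsky and
Luo~\cite{HL26} identified embedded carpets as the obstruction to
passing from topological to quasisymmetric equivalence.

A round carpet of positive area has non-M\"obius quasisymmetric
deformations into other round carpets~\cite{BKM09}. That construction
does not prescribe the target, and so produces neither self-maps nor
equivalences of given carpets. The doubled slit carpet of
Merenkov~\cite{Mer10} has uncountably many quasisymmetries, but the
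slit carpet has no quasisymmetric embedding in the plane~\cite{MW13}.
We know of no earlier carpet whose quasisymmetries were shown to be
dense in its homeomorphisms.

Mackay, Tyson and Wildrick~\cite{MTW13} proved that $S_\bn$ is an
Ahlfors $2$-regular Loewner space whenever its area is positive.
Eriksson-Bique and Gong~\cite{EG21} obtained Poincar\'e inequalities
for complements of uniformly sparse families of domains.
Condition~(S) is close in spirit to their separation hypothesis.

The outline of our construction is the back-and-forth argument for
countable dense sets, which goes back to Cantor and, in Euclidean
space, to Brouwer~\cite{Bro13}. Its local ingredients are radial
stretchings and solutions of the Beltrami equation, both standard in
quasiconformal surgery. The work lies in keeping the dilatation bounded
through infinitely many nested modifications.

\subsection{The mechanism of the proof}

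By (D), close to the current image of a hole there is a much smaller
hole of the other carpet. A radial stretching carries the first onto
the second. Its dilatation is a ratio of logarithms of relative sizes,
which is bounded when $G\asymp G'$. These stretchings are nested, so
their dilatations would multiply. We therefore first make the map
conformal near the hole. Doing so on a disk of relative radius $\sigma$
increases the dilatation nearby by a factor $1+O(\sigma^2)$. The
stretching needs $\sigma=a(r)^{q/2}$ with $q<2$, which explains the
integral in~\eqref{main:gauge}.

This procedure works only below a scale that depends on the initial
map. To deal with larger holes, we first apply it repeatedly to the
identity. The result is a map close to the identity that replaces all
holes of intermediate size by arbitrarily small ones.

For rigidity, differentiability forces the regions where holes are
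stretched to have summable area. Under~\eqref{main:R}, lattices of holes
are then mapped to lattices at infinitely many scales. Counting shows
that the Jacobian is constant on the carpet, so the map is
bi-Lipschitz. An extremal argument for the integer displacement of
neighboring holes shows that it is an isometry.

Sections~\ref{sec:systems}--\ref{sec:classification} prove
Theorem~\ref{main:classification}.
Sections~\ref{sec:gauge}--\ref{sec:lattice} prove
Theorem~\ref{main:central}, and Section~\ref{sec:examples} gives
examples.

\section{Geometry and systems of holes}\label{sec:systems}

Disks are open, and $\lambda B$ is the disk concentric with $B$ whose
radius is $\lambda$ times that of $B$. For an open set $\Omega$, let
$\inr\Omega$ be the supremum of the radii of disks in $\Omega$. We write
$d_H=\diam H$. A $C$-quasidisk is the image of a disk under a
$C$-quasiconformal map of the sphere.

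We use the basic theory of planar quasiconformal maps as presented
in~\cite{AIM09,LV73}. In particular, $K$-quasiconformal maps of $\CC$
are quasisymmetric with control depending only on $K$, preserve null
sets, and have an invertible derivative almost everywhere. A
quasisymmetry $f$ between planar carpets whose peripheral circles are
uniform quasicircles extends to a quasiconformal map of the sphere,
possibly reversing orientation~\cite[Proposition~5.1]{Bon11}. Since
carpets are connected, there are also $c>0$ and $\kappa\ge1$ such that
\begin{equation}\label{sys:power}
 \frac{\diam f(E)}{\diam f(E')}\ge
 c\left(\frac{\diam E}{\diam E'}\right)^{\kappa}
 \qquad(E\subset E'),
\end{equation}
and likewise for $f^{-1}$; see~\cite[Chapters~10 and~11]{Hei01}.

The function $a$ is nondecreasing, is at most $1/e$, and tends to $0$
at $0$. By~\eqref{main:gauge}, for any $c,C>0$ there is $C'$ with
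$c\,a(cr)^C\ge a(r)^{C'}$ for all $r$. We use this without comment.
For a bounded hole $H$, define $R_H$ by
\[
 d_H=R_H\,a(R_H).
\]
It is an increasing function of $d_H$. For the unbounded hole put
$R_H=\infty$.

\begin{definition}
Let $\Omega\subset\CC$ be bounded and open. A
\emph{$(G,C_0)$-system in $\Omega$} is a family $\cH$ of
$C_0$-quasidisks in $\Omega$, again called holes, with the following
properties.
\begin{enumerate}[label=(\alph*)]
\item For distinct $H,H'\in\cH$,
\[
 \dist(H,\CC\setminus\Omega)\ge R_H/C_0,\qquad
 \dist(H,H')\ge\min\{R_H,R_{H'}\}/C_0.
\]
\item Every disk of radius $r$ in $\Omega$ meets some $H\in\cH$ with
$d_H\ge ra(r)^{C_0}$.
\end{enumerate}
\end{definition}

\begin{lemma}[Standard systems]\label{sys:standard}
Every bounded open set carries a $(G,C_G)$-system, where $C_G$ depends
only on $G$.
\end{lemma}

\begin{proof}
Let $r_j=2^{-j}$, beginning with an index for which
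$r_j>\inr\Omega$. At step $j$, choose a maximal family of disjoint disks
of radius $r_j$ in $\Omega$ that miss all earlier holes. The new holes
are the concentric disks of diameter $r_ja(r_j)$. Then (a) holds with
constant $2$. Given $B(x,r)\subset\Omega$, take $r/4<r_j\le r/2$. By
maximality, $B(x,r_j)$ meets an earlier hole or one of the disks chosen
at step $j$. In the second case the center of that disk lies in
$B(x,r)$. In both cases $B(x,r)$ meets a hole of diameter at least
$r_ja(r_j)$, which gives (b).
\end{proof}

We fix one such system in each bounded open set and call it
\emph{standard}.

\begin{lemma}[Small holes of a sparse carpet]\label{sys:sparse}
Let $X$ be $G$-sparse. For $\delta>0$, let $\cB_\delta$ be the finite
family of holes with $R_H>\delta$, and put
$\Omega_\delta=\CC\setminus\bigcup_{H\in\cB_\delta}\overline H$.
Then $\inr\Omega_\delta\to0$ as $\delta\to0$. For small $\delta$, the
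remaining holes form a $(G,C_0)$-system in $\Omega_\delta$, with $C_0$
independent of $\delta$. The carpet $X$ has positive area. Its image
under a reflection, or under a M\"obius map with pole outside $X$, is
$G$-sparse.
\end{lemma}

\begin{proof}
Property (a) is (S). If $r$ is small and $B(x,r)$ is any disk, then
$B(x,r/2)$ lies in a hole or meets $X$. In either case, using (D) in
the second, $B(x,r)$ meets a hole of diameter at least $ra(r)^{C_0}$.
If $B(x,r)\subset\Omega_\delta$, this hole has $R_H\le\delta$. This
proves both $\inr\Omega_\delta\to0$ and (b).

Take a small hole $H$, a point $x\in H$, and $P=B(x,R_H/C)$, with $C$
as in (S). Every hole $H'$ meeting $P$ has $R_{H'}\le R_H$. By (S), only
$O(4^j)$ of them satisfy $2^{-j-1}<R_{H'}/R_H\le2^{-j}$. Their total
area is therefore
\[
 O\Bigl(R_H^2\sum_{j\ge0}a(2^{-j}R_H)^2\Bigr)=o(R_H^2)
\]
by~\eqref{main:gauge}. Hence $P\cap X$ has positive area when $H$ is
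small enough.

Finally, the maps in the last assertion are $L$-bi-Lipschitz near $X$
for some $L$. Conditions (S) and (D) for $X$ at radius $r/L$ give the
same conditions for the image at radius $r$, with a larger $C$.
\end{proof}

\begin{proposition}[Invariance of the gauge]\label{sys:necessary}
If $X$ is $G$-sparse, $Y$ is $G'$-sparse and $f\in\QS(X,Y)$, then
$G\asymp G'$.
\end{proposition}

\begin{proof}
Since $X$ has positive area, a quasiconformal extension of $f$ has an
invertible derivative at some $x\in X$. Thus
$\diam f(X\cap B(x,r))\asymp r$ for small $r$. Apply (D) in two disjoint
disks of radius $r/5$ centered on $X$ and contained in $B(x,r)$. We obtain
two holes of diameter at least $ra(r)^{C}$. By~\eqref{sys:power}, their
images have diameter at least $c\,ra(r)^{C\kappa}$, and they are at
distance $O(r)$. Let $a'$ be the function associated with $G'$.
Condition (S) for $Y$ gives
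\[
 c\,ra(r)^{C\kappa}\le C'r\,a'(C'r).
\]
Taking logarithms, we get $G'=O(G)$. The same argument applies to
$f^{-1}$.
\end{proof}

\section{Local modifications of a quasiconformal map}\label{sec:local}

Suppose that $\psi$ is a homeomorphism of $\CC$, conformal outside the
closure of $D=B(z_0,s)$, with $\psi(z)=z+O(1/z)$ at infinity. The area
theorem and its standard consequences give
\begin{equation}\label{loc:koebe}
 \psi(D)\subset2D,\qquad\diam\psi(D)\ge2s,\qquad
 |\psi(z)-z|\le\frac{2s^2}{|z-z_0|}\quad(z\notin2D).
\end{equation}
Let $W=B(x,w)$, where $|x-z_0|\le2s$ and $w/s$ exceeds a large absolute
constant. Choose a smooth function $\chi$, equal to $1$ near the closure
of $\frac12W$ and to $0$ outside $W$, with $0\le\chi\le1$ and
$|\nabla\chi|\le3/w$. The map
\[
 \widetilde\psi(z)=z+\chi(z)(\psi(z)-z)
\]
satisfies $\|D\widetilde\psi-I\|=O(s^2/w^2)$ outside $\frac12W$. It is a
local homeomorphism equal to the identity outside $W$, and hence a
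homeomorphism. We call it the \emph{truncation of $\psi$ to $W$}.

\begin{lemma}[Rounding a hole]\label{loc:round}
There is $C_1=C_1(C_0)\ge2$ with the following property. If $H$ is a
bounded $C_0$-quasidisk and $x\in H$, then some $C_1$-quasiconformal map
of $\CC$ sends $H$ onto $B(x,d_H)$ and is the identity outside
$B(x,C_1d_H)$.
\end{lemma}

\begin{proof}
For a suitable disk $D=B(z_0,s)$, the exterior of $D$ is mapped
conformally onto the exterior of $H$ by a map $\psi(z)=z+O(1/z)$. It
extends to $\CC$ with dilatation bounded in terms of $C_0$.
By~\eqref{loc:koebe}, $|x-z_0|\le2s\le d_H\le4s$. Truncate $\psi$ to a
disk about $x$ whose radius is a fixed multiple of $s$. The inverse of
the truncation sends $H$ onto $D$. Follow it by a uniformly
bi-Lipschitz map, supported in the same disk, sending $D$ onto
$B(x,d_H)$.
\end{proof}

\begin{lemma}[Making the map conformal near a point]\label{loc:reset}
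There is $C_K$, depending only on $K$, with the following property. Let
$f$ be a $K'$-quasiconformal map of $\CC$ with $K'\le K$, let $W=B(x,w)$,
and let $0<r\le w/C_K$. Then $f$ can be changed inside $W$ to a map
$\widetilde f$ that is conformal on $B(x,r)$ and has dilatation at most
\[
 K'\bigl(1+C_K(r/w)^2\bigr).
\]
If $f^{-1}$ is conformal on an open subset of $f(\frac12W)$, then so is
$\widetilde f^{-1}$.
\end{lemma}

\begin{proof}
Put $s=Mr$, with $M=M(K)$ chosen below. For $z\in\CC$, let $\psi_z$ be
the principal solution of the Beltrami equation with coefficient
$\mu_f\mathbf 1_{B(z,s)}$. The vector $\psi_z(z)-z$ depends continuously
on $z$ and has length at most $2s$. Brouwer's theorem, applied to
$z\mapsto x-(\psi_z(z)-z)$ on $\overline B(x,2s)$, gives $z_0$ in this
disk with $\psi_{z_0}(z_0)=x$.

Write $\psi=\psi_{z_0}$ and $D=B(z_0,s)$. Since $\diam\psi(D)\ge2s$,
quasisymmetry gives $\psi(D)\supset B(x,r)$ if $M$ is large enough.
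Let $\widetilde\psi$ be the truncation of $\psi$ to $W$, and put
$\widetilde f=f\circ\widetilde\psi^{-1}$. The inverse
$\widetilde\psi\circ f^{-1}$ is conformal on $f(D)$. On
$f(\frac12W\setminus\overline D)$ it has the same Beltrami coefficient as
$f^{-1}$. On $f(W\setminus\frac12W)$ its dilatation is at most
$K'(1+O(s^2/w^2))$.
\end{proof}

\begin{lemma}[Sending one hole onto another]\label{loc:match}
Let $f$ be a quasiconformal map of $\CC$ that is conformal on $10^5W$,
where $W=B(x,w)$. Put
\[
 w'=w|f'(x)|,\qquad B^*=B\bigl(f(x)+\tfrac18wf'(x),\ \tfrac1{32}w'\bigr).
\]
Then $B^*\subset f(W\setminus\frac1{50}W)$. Let $H\ni x$ and
$h\subset\frac12B^*$ be bounded $C_0$-quasidisks, and suppose that
\[
 M=\log\frac{w}{20d_H}>\log C_1,\qquad
 M'=\log\frac{w'}{20d_h}>\log C_1.
\]
Then $f$ can be changed inside $W$ to a map $\widetilde f$ such that
$\widetilde f(H)=h$, the map $\widetilde f^{-1}$ is conformal on
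$f(\frac1{50}W)$, and the dilatation of $\widetilde f$ in $W$ is at most
\[
 2C_1^2\max\{M/M',M'/M\}.
\]
\end{lemma}

\begin{proof}
Normalize by similarities so that $x=f(x)=0$ and $w=f'(x)=1$. Koebe's
distortion theorem gives $|f'(z)-1|\le10^{-3}$ and $|f(z)-z|\le10^{-3}$
on $W$. This proves the first assertion.

Choose $v\in h$, so that $7/64\le|v|\le9/64$. Let $\chi$ be the radial
$2$-Lipschitz function equal to $1$ on $\frac12W$ and to $0$ outside $W$.
Set
\[
 g(z)=f(z)+\chi(z)(z+v-f(z)).
\]
Then $\|Dg-I\|<1/3$ on $W$. Thus $g$ is a $2$-quasiconformal map of $W$
onto $f(W)$ with the boundary values of $f$, and $g(z)=z+v$ on
$\frac12W$.

We change $g$ in $B(0,1/20)$, keeping its boundary values. First send
$H$ onto $B(0,d_H)$ by Lemma~\ref{loc:round}. Next map the annulus
$d_H<|z|<1/20$ onto $d_h<|z-v|<1/20$ by a radial power map, extended by
a similarity to the inner disk. Its dilatation is
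$\max\{M/M',M'/M\}$. Finally send $B(v,d_h)$ onto $h$ by
Lemma~\ref{loc:round}. The set $f(\frac1{50}W)$ lies in
$1/20<|z-v|<1/2$, where the inverse of the new map is a translation.
\end{proof}

\section{Matching two systems of holes}\label{sec:matching}

\begin{proposition}\label{match:main}
Fix gauges $G\asymp G'$, a constant $C_0\ge1$, a disk $B$, and a
quasiconformal map $F$ of $\CC$. There are $K$, $C$ and $\delta_0>0$
with the following property. Let $\Omega\subset B$ be open, with
$\inr\Omega\le\delta_0$. Let $\cH$ be a $(G,C_0)$-system in $\Omega$ and
$\cH'$ a $(G',C_0)$-system in $F(\Omega)$. Then there is a
$K$-quasiconformal map $f$ of $\CC$ such that
\[
 f=F\ \text{ on }\CC\setminus\Omega,\qquad f(\cH)=\cH',\qquad
 |f-F|\le C(\inr\Omega)^{1/K}.
\]
\end{proposition}

\begin{proof}
Take $q$ and $\beta$ that serve in~\eqref{main:gauge} for both gauges.
We choose constants in the order $K,\eps,\theta,\Lambda,L,\delta_0$.
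Each depends only on the fixed data and on its predecessors. Bounds
written as $O(1)$ may depend on all of them except $\delta_0$, and
$o(1)$ refers to $\delta_0\to0$.

Every $K$-quasiconformal map equal to $F$ outside $B$ satisfies
\begin{equation}\label{match:holder}
 C^{-1}|z-z'|^{K}\le|f(z)-f(z')|\le C|z-z'|^{1/K}\qquad(z,z'\in\overline B),
\end{equation}
with $C=C(K,F,B)$. Comparing with a nearest point outside $\Omega$, we see that
the last assertion of the proposition follows from the others. Also
$\inr F(\Omega)=o(1)$, so $R_H=o(1)$ uniformly for the holes of both
systems.

We regard the source and target planes as disjoint and call them the
two \emph{sides}. On the target side, $a$ and $R_H$ are computed from
$G'$. For each hole choose $x_H\in H$, called its center, and put
\[
 \rho_H=\frac{R_H}{100C_0},\qquad r_H=R_H\,a(R_H)^{q/2},\qquad
 P_H=B(x_H,\rho_H),\qquad A_H=B(x_H,r_H).
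\]
Then $d_H=o(r_H)$ and $r_H=o(\rho_H)$. Distinct holes on one side satisfy
\begin{equation}\label{match:sep}
 \dist(H,H_1)\ge100\min\{\rho_H,\rho_{H_1}\}.
\end{equation}

\medskip\noindent\emph{The local scale.}
We construct $K$-quasiconformal maps $f_1=F,f_2,\dots$, all equal to $F$
outside $\Omega$. For $E\subset\Omega$ put
$\Delta(E)=\diam E/\dist(E,\CC\setminus\Omega)$. Given $f_j$, define disks
$U_j(x)=B(x,u_j(x))$ on both sides by
\[
 \Delta(U_j(x))=\Lambda^{-j}\quad(x\in\Omega),\qquad
 \Delta(f_j^{-1}(U_j(y)))=\Lambda^{-j}\quad(y\in F(\Omega)).
\]
Since $\Delta$ is monotone under inclusion, $u_j$ is $1$-Lipschitz on
each side. If $y=f_j(x)$, the sets $U_j(x)$ and $f_j^{-1}(U_j(y))$
contain $x$ and have comparable diameters. By quasisymmetry,
\begin{equation}\label{match:U1}
 C_K^{-1}U_j(y)\subset f_j(U_j(x))\subset C_KU_j(y),
\end{equation}
and likewise for $f_j^{-1}$. We shall also prove
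\begin{equation}\label{match:U2}
 \theta'u_j\le u_{j+1}\le\theta u_j,\qquad\theta'=\theta'(K,\Lambda)>0,
\end{equation}
where $\theta\le1/4$.

\medskip\noindent\emph{The induction hypothesis.}
At the beginning of stage $j$, each hole is \emph{idle}, \emph{active}
or \emph{matched}, and the following hold.
\begin{enumerate}[label=(I\arabic*)]
\item The map $f_j$ sends the matched source holes bijectively onto
the matched target holes.
\item If $H$ is not matched, then $P_H\cap U_j(x_H)$ meets no matched
hole.
\item If $H$ is active, then $u_j(x_H)\le\rho_H$, and $f_j$ (or
$f_j^{-1}$, on the target side) is conformal on $A_H\cap U_j(x_H)$.
\item We have $\rho_H\le Lu_j(x_H)$ if $H$ is idle, and
$r_H\le Lu_j(x_H)$ if $H$ is active.
\end{enumerate}
Initially all holes are idle. Since $u_1$ is comparable to the distance
to the boundary, property (a) gives $\rho_H\le L_0u_1(x_H)$ with
$L_0=L_0(K,\Lambda)\ge1$. We take $L=L_0/\theta'^2$. Note that (I4)
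implies
\begin{equation}\label{match:small}
 d_H=o(u_j(x_H))\quad\text{for every unmatched }H.
\end{equation}

Odd stages act on the source side and even stages on the target side.
Write $f=f_j$ at an odd stage and $f=f_j^{-1}$ at an even stage. A hole
on the acting side is \emph{due} if it is idle with
$\rho_H\ge u_j(x_H)$, or active with $r_H\ge u_j(x_H)$. At this stage
the due idle holes become active, and the due active holes become
matched.

\medskip\noindent\emph{Working disks.}
Suppose that $H\ne H_1$ lie on one side and
$u_j(x_H)\le\rho_H\le\rho_{H_1}$. By~\eqref{match:sep} and the Lipschitz
property, $u_j(x_H)\le0.01|x_H-x_{H_1}|$ and
$u_j(x_{H_1})\le1.01|x_H-x_{H_1}|$. Therefore
\begin{equation}\label{match:disjoint}
 \tfrac13U_j(x_H)\cap\tfrac13U_j(x_{H_1})=\varnothing.
\end{equation}
In particular,~\eqref{match:disjoint} holds for any two due or active
holes on the same side. If $y_1\in\frac14U_j(y)$, then
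$y\in\frac13U_j(y_1)$. Hence a disk $\frac14U_j(y)$ contains at most one
active center.

Using~\eqref{match:U1}, choose $\eps=\eps(K)\le10^{-5}$ so that
$f(100\eps U_j(x))\subset\frac14U_j(f(x))$ for all $x$. We also require
that whichever of $\eps U_j(x)$ and $f(\eps U_j(x))$ lies on the source
side has $\Delta\le\Lambda^{-j}/100$.

Let $H$ be due and put $x=x_H$. The two choices $w=\eps u_j(x)$ and
$w=\eps^2u_j(x)$ give disjoint annuli $w/100\le|z-x|\le100w$. So for
one of them,
\begin{equation}\label{match:annulus}
 f(\{w/100\le|z-x|\le2w\})\quad\text{contains no active center}.
\end{equation}
Call $W=B(x,w)$ the \emph{working disk} of $H$. The working disks are
disjoint. Since $U_j(x)\subset P_H$, neither $W$ nor $f(W)$ meets a
matched hole. Moreover,
\begin{equation}\label{match:size}
 u_j\le C(K,\eps)\diam f(W)\quad\text{on }f(W).
\end{equation}

\medskip\noindent\emph{A due idle hole.}
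Here $w\asymp\rho_H$ by (I4). Apply Lemma~\ref{loc:reset} in $W$ with
$r=r_H$, and declare $H$ active. The bound for the dilatation is
multiplied by $1+O(a(R_H)^q)$. By (I4) and~\eqref{match:U2} for the
earlier stages, $R_H\le2^{-j}\tau$ with $\tau=o(1)$ independent of $j$.
Thus the factor is at most $1+\gamma_j$, where, by~\eqref{main:gauge}
for the two gauges,
\begin{equation}\label{match:sum}
 \sum_j\gamma_j=o(1).
\end{equation}

\medskip\noindent\emph{A due active hole.}
Now $U_j(x)\subset A_H$, so $f$ is conformal on $10^5W$. Let $w'$ and
$B^*$ be as in Lemma~\ref{loc:match}. For an unmatched hole $h$ on the
other side put
\[
 \varrho(h)=\min\{\rho_h,\theta u_j(x_h)\}.
\]
By~\eqref{match:small}, $d_h\le\varrho(h)$. We find an idle hole
$h\subset\frac12B^*$ such that
\begin{equation}\label{match:partner}
 h\cap B(x_{h'},\varrho(h'))=\varnothing
 \quad\text{for every other unmatched }h'\text{ on its side}.
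\end{equation}

By (b), the disk $\frac14B^*$ meets a hole $h_0$ with
\begin{equation}\label{match:h0}
 d_{h_0}\ge(w'/128)\,a(w'/128)^{C_0}.
\end{equation}
This hole is unmatched. If $h_i$ violates~\eqref{match:partner}, let
$h_{i+1}$ be a hole responsible for the violation. Then
$\dist(h_i,h_{i+1})<\varrho(h_{i+1})\le\rho_{h_{i+1}}$,
and~\eqref{match:sep} forces
\[
 \varrho(h_i)\le\rho_{h_i}\le\varrho(h_{i+1})/100.
\]
The sequence therefore terminates at a hole $h$
satisfying~\eqref{match:partner}, and $d_h\ge d_{h_0}$. Every point of
$h$ is within $2\sum_i\varrho(h_i)\le3\theta u_j(x_h)$ of $\frac14B^*$.
By the Lipschitz property and~\eqref{match:size},
$u_j(x_h)\le C(K,\eps)w'$. Thus $h\subset\frac12B^*$ if $\theta$ is small
in terms of $K$ and $\eps$. By~\eqref{match:annulus}, $h$ is not active,
so it is idle.

Apply Lemma~\ref{loc:match} and declare $H$ and $h$ matched. To justify
this and to estimate the dilatation, put $t=\log(1/w)$ and
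$t'=\log(1/w')$. We describe an odd stage; at an even stage $G$ and $G'$
are interchanged. By (I4), $w\asymp r_H$. Hence
\[
 M=(1-q/2)\,G(\log(1/R_H))+O(1),\qquad t/2\le\log(1/R_H)\le t,
\]
where we used $G(t)\to\infty$ and $G(t)=o(t)$ as $t\to\infty$. Since $h$ is idle, (I4)
gives $R_h=O(w')$. Together with~\eqref{match:h0}, this yields
\[
 G'(t'/2)-O(1)\le M'\le C_0G'(2t')+O(1).
\]
For small $\delta_0$ the error terms are absorbed. Then $M\asymp G(t)$
and $M'\asymp G(t')$ with constants \emph{independent of $K$}, and both
numbers are large. By~\eqref{match:holder}, $t/(2K)\le t'\le2Kt$.
So~\eqref{main:gauge} bounds the new dilatation in $W$ by $C_2K^\beta$,
where $C_2$ depends only on $G$, $G'$ and $C_0$.

Since $\beta<1$, we can fix $K$ at the outset so that
$C_2K^\beta\le K/2$ and $F$ is $(K/2)$-quasiconformal. Make all the
modifications of stage $j$ at once, and let $f_{j+1}$ be the resulting
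map from the source to the target. It is a limit of maps with finitely
many modifications, and its dilatation satisfies
\[
 K(f_{j+1})\le\max\{K/2,\ (1+\gamma_j)K(f_j)\}.
\]
By~\eqref{match:sum}, $K(f_{j+1})\le\frac K2\prod_i(1+\gamma_i)\le K$ when
$\delta_0$ is small.

\medskip\noindent\emph{Completion of the induction.}
On the source side,~\eqref{match:U2} is clear for large $\Lambda$. For a
target point $y'$, the points $f_j^{-1}(y')$ and $f_{j+1}^{-1}(y')$
coincide or lie in a common set with $\Delta\le\Lambda^{-j}/100$. Hence
\[
 \tfrac12\Lambda^{-j}\le\Delta\bigl(f_{j+1}^{-1}(U_j(y))\bigr)\le2\Lambda^{-j}.
\]
The diameters of the preimages of $U_{j+1}(y)$ and $U_j(y)$ under
$f_{j+1}$ thus have ratio comparable to $1/\Lambda$. Quasisymmetry
gives~\eqref{match:U2}, once $\Lambda$ is large in terms of $K$ and
$\theta$.

Condition (I1) holds because the working disks miss the previously
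matched holes and have disjoint images. For (I2), only newly matched
holes need to be considered. On the other side, (I2)
is~\eqref{match:partner}. On the acting side, let $H$ be newly matched
and $H_1$ unmatched. If $\rho_{H_1}\le\rho_H$, then $H$ misses $P_{H_1}$
by~\eqref{match:sep}. Otherwise $H\subset\frac13U_j(x_H)$ misses
$U_{j+1}(x_{H_1})$ by~\eqref{match:disjoint}.

Condition (I3) holds for newly active holes by construction. For the
remaining active holes on the acting side,~\eqref{match:disjoint} shows
that the map is unchanged on $U_{j+1}(x_H)$. Let $y_1$ be an active center
on the other side, and suppose that $V=\theta U_j(y_1)$ meets $f(W)$ for
a working disk $W=B(x,w)$. By~\eqref{match:size} and quasisymmetry,
$\diam f^{-1}(V)\le w/100$ if $\theta$ is small in terms of $K$ and
$\eps$. Then~\eqref{match:annulus} gives $|f^{-1}(y_1)-x|<w/100$, so
$V\subset f(\frac1{50}W)$. Both Lemma~\ref{loc:reset} and
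Lemma~\ref{loc:match} preserve conformality of the inverse on open
subsets of this set. This proves (I3).

After a stage $j$ on its own side, an idle hole has $\rho_H<u_j(x_H)$ and
an active hole has $r_H<u_j(x_H)$. With~\eqref{match:U2}, this gives (I4)
at stages $j+1$ and $j+2$. The choice of $L$ also covers the first two
stages.

Finally, $u_j(x_H)\to0$, so (I4) shows that every hole is eventually
matched. The map is never changed again on a matched hole. The maps
$f_j$ form a normal family of $K$-quasiconformal maps equal to $F$ outside
$\Omega$, and any subsequential limit has the required properties.
\end{proof}

\section{Intermediate holes and the classification}\label{sec:classification}

In Proposition~\ref{match:main}, the scale $\delta_0$ depends on $F$,
while a map $F$ that matches all holes above a given scale depends on
that scale. The next lemma removes this circularity.

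\begin{lemma}[Replacing holes by smaller ones]\label{class:erase}
Fix $G$, $C_0$ and a disk $B$. There are $C,\alpha,\delta_1>0$ such that
the following hold for every open set $\Omega\subset B$ with
$\inr\Omega\le\delta\le\delta_1$. In both statements $\Psi$ is a
quasiconformal map of $\CC$, equal to the identity outside $\Omega$,
with $|\Psi-\id|\le C\delta^\alpha$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $E,E'\subset\Omega$ be finite, and let $\cH,\cH'$ be
$(G,C_0)$-systems in $\Omega\setminus E$ and $\Omega\setminus E'$. Then
$\Psi(\cH)=\cH'$ for some $\Psi$.
\item Let $E\subset\Omega$ be finite, and let $\cH$ be a $(G,C_0)$-system
in $\Omega$. There are arbitrarily small disks $D_e$ centered at the
points $e\in E$ with the following property. Put
$\Omega^*=\Omega\setminus\bigcup_e\overline{D_e}$. For every finite
$N\subset\Omega^*$, some $\Psi$ sends $\cH$ onto the union of
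$\{D_e:e\in E\}$ and the standard system in $\Omega^*\setminus N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $C_0\ge C_G$. Suppose that $Z$ is $\sigma$-separated
and $\inr O\le2\sigma$. Every disk of radius $r$ in $O$ then contains a
disk of radius $r/10$ missing $Z$. So the standard system in
$O\setminus Z$ is also a system in $O$, with a constant depending only on
$G$. For small $\sigma$, Proposition~\ref{match:main} with $F=\id$ carries
any $(G,C_0)$-system in $O$ onto it, with displacement $O(\sigma^{1/K})$.

For (i), by passing through $E\cup E'$ and replacing $\Omega$ by a subset,
we may assume that $E=\varnothing$. Put
$\Omega_i=\Omega\setminus2^{-i}\Z^2$, so that $\inr\Omega_i\le2^{-i}$.
Start with $\delta\le2^{-i_0}<2\delta$, and apply the preceding
observation to
\[
 \Omega\supset\Omega_{i_0}\supset\Omega_{i_0+1}\supset\dots\supset
 \Omega_i\supset\Omega_i\setminus E',
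\]
where $i$ is so large that $E'$ is $2^{-i}$-separated. The composition
sends $\cH$ onto the standard system in $\Omega_i\setminus E'$. The
displacements sum to $O(\delta^{1/K})$. The chain of lattice removals
starting from $\Omega\setminus E'$ sends $\cH'$ onto the same system.
Compose the first map with the inverse of the second.

For (ii), take $i$ large and let $D_e$ have diameter $2^{-i}a(2^{-i})$.
Let $Z$ consist of the points of $2^{-i}\Z^2\cap\Omega$ at distance at
least $2^{-i}$ from $E$. Let $\cH''$ be the standard system in
$\Omega^*\setminus Z$. We claim that $\cH''\cup\{D_e\}$ is a system in
$\Omega\setminus Z$, with a constant depending only on $G$.
Property (a) is immediate for large $i$. A disk in $\Omega\setminus Z$
has radius at most $3\cdot2^{-i}$. It either meets some $D_e$ or lies in
$\Omega^*\setminus Z$, and (b) follows in both cases. Now apply (i) in
$\Omega$ to send $\cH$ onto $\cH''\cup\{D_e\}$. Then apply (i) in
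$\Omega^*$ to send $\cH''$ onto the standard system in
$\Omega^*\setminus N$.
\end{proof}

We recall a standard consequence of the quasiconformal extension
theorems~\cite[Chapter~II, \S8]{LV73}. Suppose that
$D_1,\dots,D_p$ are quasidisks in the sphere with disjoint closures, and
that the same is true of $D_1',\dots,D_p'$. If $F_i$ are
orientation-preserving quasiconformal maps of the sphere with
$F_i(D_i)=D_i'$, then a single quasiconformal map of the sphere agrees
with $F_i$ on $\overline{D_i}$ for all $i$.

\begin{proof}[Proof of Theorem~\ref{main:classification}]
By Proposition~\ref{sys:necessary} and Whyburn's theorem, it suffices
to prove (i) and (ii) when $G\asymp G'$.

A homeomorphism $X\to Y$ preserves peripheral circles and extends to a
homeomorphism $\Phi$ of the sphere. By the last assertion of
Lemma~\ref{sys:sparse}, we may assume that $\Phi$ preserves orientation
and fixes $\infty$. For small $\delta$, let $\cB,\Omega$ and
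$\cB',\Omega'$ be given by that lemma for $X$ and $Y$. Below, $o(1)$ refers
to $\delta\to0$.

For $H\in\cB\cup\Phi^{-1}(\cB')$, define $D_H$ and $D_H'$ as follows. Put
$D_H=H$ if $H\in\cB$. For each of the remaining holes choose a point
inside it, and let $D_H$ be the disk about this point supplied by
Lemma~\ref{class:erase}(ii), with $\overline{D_H}\subset H$. Define
$D_H'\subset\Phi(H)$ in the same way from $\cB'$. Put
\[
 \Omega^*=\CC\setminus\bigcup_H\overline{D_H},\qquad
 \Omega'^*=\CC\setminus\bigcup_H\overline{D_H'}.
\]
The holes that have been replaced by disks have diameter $o(1)$. Composing
$\Phi$ on both sides with homeomorphisms supported near these holes, we
obtain a homeomorphism $\overline{\Omega^*}\to\overline{\Omega'^*}$ within
$o(1)$ of $\Phi$. By the extension statement above, both domains are
polygonal in suitable quasiconformal coordinates. A homeomorphism of
compact polygonal surfaces is a uniform limit of piecewise linear
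homeomorphisms~\cite[Chapter~6]{Moi77}, and these extend over the
complementary polygons. Hence there is a quasiconformal map $F$ of $\CC$
with
\[
 F(\Omega^*)=\Omega'^*,\qquad|F-\Phi|=o(1)\ \text{ on }\overline{\Omega^*}.
\]

Only now do we choose a finite set $N\subset\Omega^*$. We take it so
dense that Proposition~\ref{match:main} applies to $F$ and
$\Omega^*\setminus N$, with $|f-F|\le\delta$. The resulting map $f$ sends
the standard $G$-system in $\Omega^*\setminus N$ onto the standard
$G'$-system in $\Omega'^*\setminus F(N)$. It also sends each $D_H$ onto
$D_H'$. Let $\Psi$ and $\Psi'$ be the maps of
Lemma~\ref{class:erase}(ii) for the small holes of $X$ and $Y$, with the
finite sets $N$ and $F(N)$. Then
\begin{equation}\label{class:map}
 \Psi'^{-1}\circ f\circ\Psi
\end{equation}
is a quasiconformal map of $\CC$ sending the holes of $X$ onto the holes
of $Y$. Its restriction to $X$ belongs to $\QS(X,Y)$. Since $\Psi$ and
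$\Psi'$ move points by $o(1)$ and $\Psi(X)\subset\overline{\Omega^*}$,
this restriction is within $o(1)$ of $\Phi$. This proves (i).

For (ii), normalize both carpets so that $H_1$ and $F_0(H_1)$ are the
unbounded holes, and $F_0$ preserves orientation and fixes $\infty$.
Take $\delta$ so small that $H_i\in\cB$ and $F_0(H_i)\in\cB'$ for all $i$.
Use Lemma~\ref{class:erase}(ii) to add disks on one side until $\Omega^*$
and $\Omega'^*$ have equally many complementary components. The extension
statement gives a quasiconformal map $F$ with $F(\Omega^*)=\Omega'^*$ and
$F=F_0$ on each $\overline{H_i}$. The map~\eqref{class:map} then agrees
with $F_0$ on each $\overline{H_i}$.
\end{proof}

\section{The gauge of a carpet with central holes}\label{sec:gauge}

Give the unbounded hole of $S_\bn$ generation $0$. A hole $H$ of
generation $k\ge1$ has side $s_k$ and is centered in a cell of side
$s_{k-1}$, which we call its parent. Consequently,
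\begin{equation}\label{cent:sep}
 \dist(H,H')\ge s_{k-1}/3\quad
 \text{for every other hole $H'$ of generation at most }k.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{main:central}\textup{(i)}]
Put $g_k=\log n_k$ and $t_k=g_1+\dots+g_k=\log(1/s_k)$. Let $G(t_k)=g_k$
for $k\ge1$, interpolate linearly, and make $G$ constant on
$(-\infty,t_1]$. Monotonicity and~\eqref{main:F} give $b>0$ such that
\[
 g_l\le C(l/k)^bg_k\quad(l\ge k),\qquad t_k\asymp kg_k.
\]
In particular $g_{k+1}\asymp g_k$ and $t_{k+1}\asymp t_k$. For $l\ge k$ we
obtain $t_l/t_k\ge c(g_l/g_k)^{1+1/b}$. This is the first condition
in~\eqref{main:gauge}, with $\beta=b/(b+1)$. If $q$ is as
in~\eqref{main:F} and $q<q_1<2$, then
\[
 \int_{t_1}^\infty e^{-q_1G(t)}\,dt\le\sum_kg_{k+1}n_k^{-q_1}<\infty.
\]
Thus $G$ is a gauge.

Suppose that two holes are at distance less than $r/5$, and let $k$ be
the larger of their generations. By~\eqref{cent:sep}, $s_{k-1}<3r/5$, so
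$a(r)\ge1/n_k$. The smaller hole has diameter
$\sqrt2s_{k-1}/n_k<ra(r)$. This proves (S).

For (D), let $2s_k\le r<2s_{k-1}$ with $k\ge3$. A level-$k$ cell containing
$x$ lies in $B(x,r)$, and its central hole has side
$s_{k+1}\ge r/(2n_kn_{k+1})$. Since $r<s_{k-2}$, we have
$a(r)\le1/n_{k-2}$. Hence $s_{k+1}\ge ra(r)^C$, and $S_\bn$ is $G$-sparse.

Define $g_k',t_k',G'$ in the same way from $\bbm$. If $g_k\asymp g_k'$, then
$t_k\asymp t_k'$, and so $G\asymp G'$. Conversely, suppose that
$G\asymp G'$, and for large $k$ choose $l$ with $t_l'\le t_k<t_{l+1}'$. Then
\[
 k\asymp\int_0^{t_k}\frac{dt}{G(t)}\asymp\int_0^{t_k}\frac{dt}{G'(t)}\asymp l.
\]
Therefore $g_k=G(t_k)\asymp g_l'\asymp g_k'$.
Theorem~\ref{main:classification} completes the proof.
\end{proof}

\section{Distorted holes and the Jacobian}\label{sec:jacobian}

In this section $S=S_\bn$ has positive area, $S'=S_\bbm$, and
$f\in\QS(S,S')$. We extend $f$ quasiconformally to the sphere. Then $S'$
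has positive area too, so $n_k\to\infty$ and $m_l\to\infty$. Write
$s_l'=(m_1\cdots m_l)^{-1}$.

Call a hole of generation $k$ \emph{$\eps$-distorted} if the side of its
image does not lie in $[s_kn_k^{-\eps},s_kn_k^{\eps}]$. The next lemma
does not require monotonicity, so it applies to $f^{-1}$ as well.

\begin{lemma}[Distorted holes are rare]\label{jac:rare}
For every $\eps\in(0,1)$ there is $q<2$ such that, for almost every
$x\in S$ and every $T>0$, the sum of $n_k^{-q}$ over those $k$ for which
$B(x,Ts_{k-1})$ meets an $\eps$-distorted hole of generation $k$ is finite.
\end{lemma}

\begin{proof}
Put $\sigma=\eps/(2\kappa)$, with $\kappa$ as in~\eqref{sys:power}, and
$q=2-2\sigma$. For a hole $H$ of large generation $k$, let $N_H$ be the
concentric closed square whose side is the least odd multiple of $s_k$
exceeding $s_kn_k^\sigma$. It lies in the parent of $H$.
By~\eqref{sys:power},
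\[
 \diam f(\partial H)\le\diam f(N_H\cap S)\le
 Cn_k^{\kappa\sigma}\diam f(\partial H).
\]
If $H$ is $\eps$-distorted, the ratio $\diam f(N_H\cap S)/\diam N_H$ is
therefore at least $cn_k^{\eps/2}$ or at most $Cn_k^{-\eps/2}$.

Let $E_M$ be the set of $x\in S$ such that
\[
 M^{-1}|z-x|\le|f(z)-f(x)|\le M|z-x|\qquad\text{for all }z\in S.
\]
These closed sets exhaust $S$ up to a null set. Fix $M$. There is $k_M$ such
that $N_H\cap E_M=\varnothing$ for every distorted hole of generation at
least $k_M$. Let $\mathcal D$ consist of those among these holes whose
parents meet $E_M$.

The squares $N_H$, $H\in\mathcal D$, have disjoint interiors. Indeed, the
parent of a later hole either lies in $N_H$ or has interior disjoint from
it, and in the first case it misses $E_M$. Writing $k=k(H)$ for the
generation and comparing areas, we get
\[
 \sum_{H\in\mathcal D}s_{k-1}^2n_k^{-q}\le1.
\]
Hence $\sum_{H\in\mathcal D}n_k^{-q}\mathbf1_{\{\dist(x,H)<Ts_{k-1}\}}$
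is integrable in $x$, and so is finite almost everywhere. If $x$ is a
density point of $E_M$ and $k$ is large, every cell of level $k-1$ that
meets $B(x,Ts_{k-1})$ also meets $E_M$. This proves the assertion almost
everywhere on $E_M$. Let $M$ and $T$ run through the positive integers.
\end{proof}

\begin{proposition}\label{jac:bilip}
If $\bn$ is nondecreasing and satisfies~\eqref{main:R}, then
$f:S\to S'$ is bi-Lipschitz.
\end{proposition}

\begin{proof}
Let $x$ be a density point of $S$ at which $f$ has an invertible
derivative $A$, and suppose that $y=f(x)$ is a density point of $S'$.
Almost every $x\in S$ has these properties. Put $J(x)=|\det A|$. For any
fixed $T'$ and all large $k$, density implies that $B(x,T's_{k-1})$ meets no
hole of generation less than $k$. In this disk the centers of the
generation-$k$ holes therefore fill a square lattice of mesh $s_{k-1}$.
The same is true at $y$.

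Fix $T\ge10$. Constants $c,C$ below may depend on $f$, $x$ and $T$. For
large $k$, consider the holes of generation $k$ that meet $B(x,Ts_{k-1})$,
and let $l=l(k)$ be the largest generation among their images. There
are at least two images, and they lie in $B(y,Cs_{k-1})$.
By~\eqref{cent:sep} and~\eqref{sys:power},
\begin{equation}\label{jac:basic}
 s_{l-1}'\le Cs_{k-1},\qquad s_l'\ge c\,s_{k-1}n_k^{-\kappa}.
\end{equation}
Call $k$ \emph{good for $x$} if every hole of generation $l$ that meets
$B(y,Ts_{l-1}')$ has a preimage of generation at most $k$.

Suppose that $k$ is large and good, and put $\lambda=s_{l-1}'/s_{k-1}$.
Applying~\eqref{cent:sep} to two of these preimages gives
$s_{k-1}\le Cs_{l-1}'$. By density, all the images considered above have
generation exactly $l$, and all the preimages have generation exactly
$k$. There are at least $\pi(T-1)^2$ images. Their parents have disjoint
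interiors and lie in
$y+A\bigl(B(0,(T+1)s_{k-1}+\|A^{-1}\|s_{l-1}')\bigr)$. Comparing areas,
\[
 (T-1)\lambda\le\sqrt{J(x)}\,\bigl(T+1+\|A^{-1}\|\lambda\bigr).
\]
The same count for the preimages gives the corresponding inequality for
$1/\lambda$ and $A^{-1}$. Thus, for large $T$,
\begin{equation}\label{jac:count}
 s_{l-1}'/s_{k-1}=\sqrt{J(x)}+O(1/T),
\end{equation}
where the implied constant depends only on $A$.

We claim that any two points outside a fixed null set have infinitely
many common good indices. Suppose first that
$\log n_{k+1}/\log n_k\to\infty$ along a subsequence.
By~\eqref{jac:basic} and~\eqref{sys:power} for $f^{-1}$, the preimages in
the definition of goodness have side at least
$c\,s_{k-1}n_k^{-\kappa^2}$. Along the subsequence this eventually exceeds
$s_{k+1}$, so all its large terms are good.

Now suppose that $\sum n_k^{-q}=\infty$ for all $q<2$. Apply
Lemma~\ref{jac:rare} to $f^{-1}$ with the parameter $1/4$, obtaining
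$q'<2$. Choose $\eps\le1/4$ with $(1+\eps)q'<2$, and apply the lemma to $f$
with this $\eps$. Discard those $k$ for which $B(x,Ts_{k-1})$ meets an
$\eps$-distorted hole of generation $k$. For the remaining $k$,
\[
 s_kn_k^{-\eps}\le s_l'\le s_kn_k^{\eps},\qquad m_l\le Cn_k^{1+\eps}.
\]
Since $\bn$ is nondecreasing, the intervals $[s_kn_k^{-1/4},s_kn_k^{1/4}]$
are disjoint, so $k\mapsto l$ is injective on these indices. Discard also
those $k$ for which $B(y,Ts_{l-1}')$ meets a $\frac14$-distorted hole of
generation $l$. Over the indices discarded at this second step,
\[
 \sum n_k^{-(1+\eps)q'}\le C\sum m_{l(k)}^{-q'}<\infty.
\]
For every large surviving $k$, the preimages have side at least
\[
 s_l'm_l^{-1/4}\ge c\,s_kn_k^{-9/16}>s_k/n_k\ge s_{k+1},
\]
and so $k$ is good. Hence, for some $q<2$ and almost every $x$, the sum of
$n_k^{-q}$ over the indices that are not good for $x$ is finite. The full
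series diverges, which proves the claim.

Apply~\eqref{jac:count} to two such points at a large common good index.
Since $m_l\to\infty$, the two values of $l$ coincide. Letting $T\to\infty$,
we conclude that $J$ is almost everywhere constant on $S$. Thus $f$
multiplies the area of subsets of $S$ by a constant.

Both carpets are Ahlfors $2$-regular for
area~\cite[Proposition~3.1]{MTW13}. For distinct $x,z\in S$, quasisymmetry
places $f(S\cap B(x,|x-z|))$ between two balls of $S'$ whose radii are
comparable to $|f(x)-f(z)|$. Comparing areas gives
$|f(x)-f(z)|\asymp|x-z|$.
\end{proof}

\section{Lattice steps and global rigidity}\label{sec:lattice}

\begin{proposition}\label{lat:rigid}
Suppose that $n_k\to\infty$ and $m_l\to\infty$. If
$f:S_\bn\to S_\bbm$ is a bi-Lipschitz homeomorphism, then $\bn=\bbm$ and
$f$ is the restriction of an element of $D_4$.
\end{proposition}

\begin{proof}
The maps $f$ and $f^{-1}$ change the sides of peripheral squares by a
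bounded factor, while the ratios of consecutive side lengths tend to
infinity. Hence there is $k_0\in\Z$ such that, for all large $k$, the map
$f$ sends the peripheral squares of generation $k$ bijectively onto those
of generation $k+k_0$. There are $\prod_{i<k}(n_i^2-1)$ holes of generation
$k$. It follows that $n_k=m_{k+k_0}$ for large $k$. Rescale the target so
that $s_{k+k_0}'=s_k$ for all large $k$. From now on we consider only such
levels.

For a cell $P$ of level $k$, let $z_P$ be its center, and let $c(P)$ be the
center of the image of its central peripheral square. Then $c$ is a
bijection onto the centers of the target cells of side $s_k$. Let
$\|\cdot\|$ be the maximum norm. Taking suprema over all large levels,
define
\[
 M=\sup\frac{\|c(P)-c(P')\|}{s_k},\qquad
 M'=\sup\frac{2\,\|c(P)-f(z_P+\frac12s_kv)\|}{s_k}.
\]
Here $P,P'$ are distinct intersecting cells of level $k$, and
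$v\in\{-1,0,1\}^2\setminus\{0\}$. Both suprema are finite. The first is
taken over positive integers and is therefore attained.

Put $n=n_{k+1}$. The segment from $z_P$ to $z_P+\frac12s_kv$ leaves the
central hole at $z_P+\frac12s_{k+1}v$. The image of this point lies on a
square of side $s_{k+1}$ centered at $c(P)$, and so is at distance exactly
$\frac12s_{k+1}$ from $c(P)$ in the maximum norm. The segment then passes
through the centers of $(n-1)/2$ successive cells of level $k+1$. Using
$M'$ at the two ends of this chain and $M$ in between, we obtain
\begin{equation}\label{lat:step}
 \frac{2\,\|c(P)-f(z_P+\frac12s_kv)\|}{s_k}\le\frac{1+2M'+(n-3)M}{n}.
\end{equation}
If $M'>M$, the right side is at most $(2M'+M)/3<M'$ for every $n\ge3$,
which is impossible. Hence $M'\le M$. Now take a pair $P,P'$ attaining
$M$, and apply~\eqref{lat:step} to both cells at the midpoint of their
centers. This gives $nM\le1+(n-1)M$, so $M=1$.

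The same argument applies to $f^{-1}$. Thus, at each large level, $c$
induces an isomorphism between the intersection graphs of the source and
target cells. Call a cell \emph{interior} if it has eight neighbors. The
$3\times3$ block around an interior cell is sent onto another such block.
The intersection graph of this block has only the eight obvious
automorphisms. So $z_P\mapsto c(P)$ agrees on each block with a Euclidean
isometry. The blocks of two interior cells with a common side share six
cells, and hence give the same isometry.

For $n_k\ge7$, take in each cell of level $k-1$ the ring of subcells two
steps from the central hole. Join the rings of any two parents with a
common side by the straight row of subcells between them. All the cells
so chosen are interior. They form a side-connected family, because the
cells of level $k-1$ do. Hence there is one isometry $R_k$ with
$c(P)=R_k(z_P)$ on the whole family. Since the family meets every parent,
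$|f-R_k|=O(s_{k-1})$ on $S_\bn$. Letting $k\to\infty$, we find that $f$ is the
restriction of a Euclidean isometry.

Before the rescaling, $f$ was therefore the restriction of a similarity.
This similarity preserves the common convex hull $Q$, and so belongs to
$D_4$. Finally $S_\bbm=f(S_\bn)=S_\bn$, and the side lengths of the holes
give $\bbm=\bn$.
\end{proof}

Propositions~\ref{jac:bilip} and~\ref{lat:rigid} prove parts (ii) and (iii)
of Theorem~\ref{main:central}.

\section{Self-map groups and examples}\label{sec:examples}

All sequences in this section are nondecreasing.

\begin{example}[The Wallis sieve]
Let $W=S_\bn$ with $n_k=2k+1$. Then
\[
 \BiLip(W)=\Iso(W)=D_4,\qquad\overline{\QS(W)}=\Homeo(W).
\]
By Theorem~\ref{main:classification}(ii), every quasisymmetric
homeomorphism of $\partial Q$ extends to an element of $\QS(W)$. In
particular, this group is uncountable, and it can move a corner to any
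point of the outer square. For every $p$, it acts transitively on ordered
$p$-tuples of distinct peripheral circles. The part of $W$ in a cell of
level $j$ is a scaled copy of the carpet with sequence $(2(k+j)+1)_k$.
By Theorem~\ref{main:central}(i), it is quasisymmetrically equivalent to
$W$.
\end{example}

\begin{example}[Polynomial and exponential growth]
All carpets with $n_k\asymp k^\alpha$, $\alpha>1/2$, are quasisymmetrically
equivalent to $W$, although no two distinct ones are bi-Lipschitz
equivalent. By~\cite{MTW13}, such a carpet supports a $1$-Poincar\'e
inequality exactly when $\alpha>1$, so both behaviors occur in this one
class. The sequences $n_k\asymp\exp(k^\alpha)$, $\alpha>0$, also
satisfy~\eqref{main:F}. They give a continuum of distinct quasisymmetric
classes, each with a dense quasisymmetry group.
\end{example}

\begin{example}[Rigid carpets of positive area]
If $n_k\asymp\sqrt k\,\log(k+1)$, then $\sum n_k^{-2}<\infty$, but
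$\sum n_k^{-q}=\infty$ for every $q<2$. Thus $S_\bn$ is an Ahlfors
$2$-regular Loewner subset of the plane with $\QS(S_\bn)=D_4$. The
function $G$ of Section~\ref{sec:gauge} is still defined for such
sequences, and (S), (D) and the first condition in~\eqref{main:gauge}
still hold. For $n_k\asymp\sqrt k\,\log^2(k+1)$, which is rigid for the
same reason, the integral in~\eqref{main:gauge} converges with $q=2$. So
$q<2$ cannot be replaced by $q\le2$ in
Theorem~\ref{main:classification}. At the other extreme, $n_k=3^{k!}$ gives
a rigid carpet by the second alternative in~\eqref{main:R}.
\end{example}

\section{Scope of the results}

Theorem~\ref{main:central} is complete for nondecreasing sequences with
$n_{2k}\le n_k^C$ whose carpets have positive area. It does not decide the
range between this growth condition and the second alternative
in~\eqref{main:R}; the sequence $n_k=3^{2^k}$ is an example. The condition
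$\beta<1$ was used to absorb the change of scale caused by nested
stretchings, and that range would require a more economical choice of
partners. Sequences that are not monotone are covered by
Theorem~\ref{main:classification} only when their carpets are sparse.

The maps in Theorem~\ref{main:classification}(i) have no common bound on
their dilatation, as must be the case when the limit is not
quasisymmetric. The construction is planar: Lemma~\ref{loc:reset} relies
on the measurable Riemann mapping theorem, and we make no claim about
Sierpi\'nski spaces in higher dimensions.

\end{document}
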